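\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,geometry}
\newcounter{paraga}[section]
\newcommand{\paraga}{\medskip\stepcounter{paraga}\noindent{\bf\arabic{paraga}.}\ }
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\def\A{\mathbb A}\def\R{\mathbb R}\def\T{\mathbb T}\def\Z{\mathbb Z}\def\Sp{\mathbb S}
\def\eps{\varepsilon}\def\om{\omega}\def\d{\partial}
\def\Per{\mathrm{Per}}\def\id{\mathrm{id}}
\def\bA{\mathbf A}\def\cO{\mathcal O}\def\cK{\mathcal K}
\def\bu{\smallskip\noindent$\bullet$\ }

\title{\bf Examples of nearly integrable systems on $\A^3$\\ with orbits dense in the energy level}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $h(r)=\frac12\|r\|^2$ on $\A^3=\T^3\times\R^3$. We construct smooth Hamiltonians $H$, arbitrarily close to $h$ in the $C^\infty$ topology, with an orbit which is dense in the five-dimensional level $H^{-1}(\frac12)$. The same holds on every level in a prescribed compact interval of positive energies. This answers a question of Herman for three degrees of freedom, the smallest number allowed by KAM theory.
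\end{abstract}

\section{Introduction and main result}

In this paper we construct {\em a priori} stable nearly integrable systems with three degrees of freedom in which one orbit is dense in a whole energy level.

We write $\T=\R/\Z$, $(\theta,r)$ for the coordinates of $\A^3$, $\Sp$ for the unit sphere of $\R^3$, and $h(r)=\frac12\|r\|^2$. Marco and Sabbagh \cite{MS} studied the systems $h+\frac1nU(\theta_2,\theta_3)+f_n$, with $U$ generic in $C^\kappa$ and $f_n$ a suitable function of $C^{\kappa-1}$ norm at most $\frac1n$. Given $\delta>0$, they found for large $n$ an orbit whose projection to the space of actions is $\delta$--dense in the projected energy level. For a fixed system $\delta$ stays positive, and the angles are not controlled. The strongest conclusion of this kind is the subject of a question of Herman \cite{He}: is there a smooth Hamiltonian, $C^\kappa$ close to $h$, with an orbit dense in an energy level?

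Kaloshin and Saprykina \cite{KS} obtained an orbit whose closure has maximal Hausdorff dimension, and Kaloshin, Zhang and Zheng \cite{KZZ} one whose closure has positive measure. The closest result known to us is that of Guardia and Kaloshin \cite{GK}, where the closure contains a family of KAM tori of almost full measure. Results on generic Arnold diffusion, such as \cite{KZ} and the recent preprint \cite{Gu}, concern visits to prescribed open sets of actions. Dense orbits are known for $C^1$--generic symplectic maps \cite{ABC} and for certain perturbations of linear Hamiltonians \cite{FS}. We will prove the following.

\begin{theorem}\label{main}
For every integer $\kappa\geq2$ and every $\eps>0$ there is $g\in C^\infty(\T^3\times\Sp)$, with $\|g\|_{C^\kappa}<\eps$, such that
$$
H(\theta,r)=\tfrac12\|r\|^2\big(1+g(\theta,r/\|r\|)\big)
$$
has, for each $e>0$, an orbit which is dense in $H^{-1}(e)$.
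\end{theorem}

Cutting $g$ off near $r=0$ and near infinity gives a statement in the form of \cite{MS}.

\begin{cor}
There are functions $f_n\in C_c^\infty(\A^3)$, with $\|f_n\|_{C^n}\leq\frac1n$, such that $H_n=h+f_n$ has an orbit dense in $H_n^{-1}(e)$ for every $e\in[\frac1{2n},n]$.
\end{cor}

With two degrees of freedom the KAM tori separate the levels, so the dimension cannot be lowered. These are examples: we do not prescribe a potential $U$, and we claim nothing about generic or analytic perturbations.

We will build an open, dense and connected invariant set, called a tube, which is a bundle with Anosov fibres over a flow with zero exponents. The tube grows by steps, and its complement is kept under complete control at each step. A new piece of tube has to be far less hyperbolic than the previous ones, and the main difficulty is to attach it to them. The plan is as follows.

\bu Section 2 introduces spots, which are open sets of closed orbits (the name comes from \cite{GT1}), and the roads which connect them.

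\bu Section 3 fills integrable regions with spots and roads. As in \cite{MS}, we start from the resonant great circles through two opposite points of $\Sp$.

\bu Section 4 realizes prescribed maps exactly as return maps of small perturbations. Approximation by shears and renormalization near the identity go back to \cite{Tu,BT2,BGH}. A high order splitting into shears followed by a small correction is also used in \cite{Se}. The Anosov island is that of Katok and Przytycki \cite{Ka,Pr}, in the form given by Berger and Turaev \cite{BT1}.

\bu Section 5 constructs the dense tube.

\bu Section 6 makes it transitive. The mechanism combines scattering maps \cite{DLS} with recurrence, as in \cite{GT2,GLS}; see also \cite{NP,Pa}.

\section{Spots, roads and networks}

\paraga A {\em system} on a manifold of dimension $3$ or $5$ is a closed $2$--form $\om$ of maximal rank with oriented kernel. Its orbits are the leaves of the kernel, and their parametrization will not matter. A time-periodic Hamiltonian $K$ on a symplectic manifold $S$ defines the system $\om_S-dK\wedge dt$ on $S\times\T$. A system with a global section is determined by its symplectic return map. We start from $Y=\T^3\times\Sp$ with $\om=d\lambda_0$, $\lambda_0=r\cdot d\theta$.

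To {\em perturb} a system is to add an exact form $d\beta$. The perturbation is {\em small} when $\beta$ can be taken in any prescribed $C^\infty$ neighborhood of $0$, all earlier choices being fixed. Countably many successive small perturbations can be chosen so that their sum converges and is small, and so that open conditions imposed along the way hold in the limit.

Let $\Per$ be the set of points whose orbit is closed and has the identity germ as Poincar\'e map. It is open, and it is a circle bundle over a symplectic manifold. The {\em spots} of an invariant open set $V$ are the components of $V\cap\Per$. For maps we use the same words through the suspension. A closed $1$--form is {\em positive} on a compact invariant set when its average along the flow is positive for every invariant probability measure. Its integral along the orbits of this set then grows linearly and uniformly.

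\begin{definition}
A {\em road} is a compact invariant set $D\times N$ inside an open product chart $D^+\times N^+$ where $\om=\om_D+\om_N$, together with a map $\sigma:N^+\to\T$, the {\em phase}. The {\em fibre} $D$ is a closed disc, $N$ is the closure of an open subset of the $3$--manifold $N^+$, and:
\begin{itemize}
\item $\Per$ is dense in $N$, and all invariant measures on $N$ have zero Lyapunov exponents;
\item $\d N$ consists of finitely many invariant tori contained in $\Per$, the {\em rims}, and of a compact set disjoint from $\Per$ near which $d\sigma=0$;
\item the {\em positive set} $N_+$, formed by the points with a compact invariant neighborhood in $N$ on which $d\sigma$ is positive, is dense and has finitely many components.
\end{itemize}
The {\em wall} of the road is $(D\times N)\setminus\Per$. The road {\em joins} two spots when both meet $D\times N'$ for one component $N'$ of $N_+$. A {\em network} on $V$ is a countable family of roads in $V$, with pairwise disjoint walls, such that any two spots of $V$ are {\em linked}, that is, connected by a finite chain of such joins.
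\end{definition}

In a road, $\Per$ is a union of fibres and lies over $N_+$. One may replace $D$ by any subdisc. One may also {\em cut} $N$ along a compact invariant subset of $\Per$, by removing a small invariant neighborhood so that the new boundary consists of tori. The result is again a road. A road contained in $\Per$, with $N$ the product of a disc and a closed orbit, is called {\em trivial}.

\paraga Let $V$ have a network. A road is {\em free} when its wall misses the walls of the network. We allow a free road to leave $V$, provided $V$ is a union of fibres in its chart.

\begin{lemma}\label{remove}
If $C=D\times N$ is free, then $V\setminus C$ has a network.
\end{lemma}

\begin{proof}
Let $S$ be a spot of $V$. A path in $S$ can be moved off $\{0\}\times N$, which has codimension two, and then pushed radially out of $C$. So $S\setminus C$ is nonempty and connected. A road $D'\times N'$ of the network meets $C$ in a compact invariant subset of $\Per$. Cut $N'$ along the projection of this subset. A path in $N'_+$ yields finitely many paths in the new positive set, and consecutive ones end in the same spot of $V$. Hence the cut roads link all the spots.
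\end{proof}

\begin{lemma}\label{merge}
Let finitely many disjoint trivial roads with rims in $V$ be given. After shrinking their fibres, and changing the network, they all lie in one free road, over one component of its positive set.
\end{lemma}

\begin{proof}
Take finitely many roads of the network which link the spots of these rims. Split each into two roads with disjoint fibres, and leave one of the two in the network. Cut the others successively, as above, so that they are disjoint from each other and from the trivial roads. Select a finite tree of components of their positive sets, including the trivial roads, in which adjacent components meet a common spot. Splitting fibres again, we may assume that each vertex has its own road.

For each edge, cut a small hole in both components inside their common spot (for a trivial road, use its rim). Connect the two rims by an arc in the four-dimensional orbit space of the spot. The arcs can be taken disjoint, with interiors away from the surfaces defined by the $\{0\}\times N$. An arc is isotropic, and the symplectic frames with a given first vector form a connected set. So the product Darboux charts at its two ends extend to a Darboux chart along it, in which a thin flat band connects the two surfaces. Round the corners and shrink all fibres to one small disc. The product structure lifts to the circle bundle.

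Since the graph is a tree, we can multiply the phases by positive integers so that their degrees on the closed orbits agree at the two ends of each band. They then extend over the bands.
\end{proof}

\section{Filling integrable regions}

\subsection{Fans, blocks and zones}

A {\em parameter surface} is a symplectic disc or annulus $\Sigma$ with its action function $b$; one more example appears in Section~\ref{initial}. A {\em hub} is a closed subdisc or subannulus $\Sigma_0=b^{-1}(\Gamma_0)$, possibly a collar of a boundary circle. A {\em centre} is a system $\om_{\Sigma'}-dK(b')\wedge dt$ on $N=\Sigma'\times\T$, where $(\Sigma',b')$ is a parameter surface. For instance, the suspension of a twist $(t,E)\mapsto(t+T(E),E)$ with $T>0$ is a centre, with action $\int T\,dE$ and frequency $1/T$.

\begin{definition}
A {\em fan} is an invariant open set with coordinates $(z,t,\theta,\rho)\in\Sigma\times\T^2\times\R$, $(b(z),\rho)\in\Omega$, in which
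\begin{equation}\label{fan}
\om=\om_\Sigma+d\alpha,\qquad \alpha=I(b,\rho)\,d\theta-K(b,\rho)\,dt,\qquad K_\rho=\rho I_\rho,\quad I_\rho\neq0 .
\end{equation}
The values of $\rho$ form an open interval, the {\em range}. Each slice $\Omega\cap\{\rho=\rho_0\}$, $\rho_0$ in the range, is connected and contains $\Gamma_0$. Over the hub, $I$ and $K$ do not depend on $b$.

A {\em block} is an invariant open set $\{(z,n)\in\Sigma\times N\mid (b(z),n)\in\mathcal U\}$ whose part over the hub is the product of $\Sigma_0$ and a centre $N$. We require a dense subset of it, also dense over the hub, to be a disjoint union of fans over $\Sigma$ and of connected open subsets of $\Per$ which meet the hub.

A {\em zone} is the product of an open disc and a centre.
\end{definition}

A small perturbation turns a zone into a block with any prescribed concentric hub. Indeed, the annuli of the centre where the frequency has nonzero derivative give fans, and those where it is a rational constant are periodic. Cover densely those where it is an irrational constant by disjoint compact annuli. On each of these add a Hamiltonian $\chi(b)B(I)$, where $B'$ consists of two adjacent opposite unimodal bumps, and $\chi>0$ is constant on the hub and decreases rapidly away from it. This gives four fans. The same applies with an annulus in place of the disc.

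Fix a smooth even function $F$, equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$, with $F'<0$ in between. For $0\leq\gamma\leq1$ set
$$
F_\gamma(y)=\gamma F(y)e^{-(1-\gamma)y^2}.
$$
If $0<\gamma<1$, then $F_\gamma'<0$ on all of $(0,1)$.

\begin{lemma}\label{open}
Let $\rho_0=p/q$ lie in the range of a fan. There is a small perturbation, compactly supported near $\{\rho=\rho_0\}$, after which a dense subset of the fan is the disjoint union of three fans and a zone. Two of the fans have domains $\Omega\cap\{\rho\gtrless\rho_0\}$. The hub remains a product, and the zone meets it and is periodic there. The closure of the zone can be made to contain a given point of $\{\rho=\rho_0\}$.
\end{lemma}

\begin{proof}
Take unimodular angles $(\tau,\vartheta)$, with $\tau$ increasing along the resonant orbits and $\vartheta=q\theta-pt+\mathrm{const}$ vanishing at the given point. The Morse lemma gives a coordinate $P$ with
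$$
\alpha=I'd\vartheta-\big(K_0(b)\pm\tfrac12P^2\big)d\tau,\qquad l=\d_PI'>0 .
$$
For fixed $b$, the function $Q=l\vartheta$ is conjugate to $P$ on $|\vartheta|<\frac12$. Choose $\gamma(b)\in[0,1]$ with compact support in the slice and connected superlevel sets, equal to $1$ near the hub and near the given point. Fix a cutoff $\chi(P)$ near $0$ and a small $Q_0>0$. For a small rational $\eps>0$, define $V_b(Q)$, vanishing for $|Q|\geq Q_0$, by
$$
V_b'(Q)=(2\pi\eps)^2\,Q\,F_{\gamma(b)}(Q/Q_0).
$$
Replace $\frac12P^2$ by $\frac12P^2+\chi(P)V_b(Q)$. For $\gamma>0$ this creates an island, whose boundary contains only parabolic fixed points and separatrices.

Outside the island, the period at a small energy $e=\frac12P^2>0$ is
$$
\frac{l(P)-2Q_0}{|P|}+\int_{-Q_0}^{Q_0}\frac{dQ}{\sqrt{2(e-V_b(Q))}} .
$$
It tends to infinity as $e\to0$, and has negative derivative for $e\leq e_0$, where $e_0$ does not depend on $\eps$. For $e\geq e_0$ the twist persists because $\eps$ is small. This gives the two side fans.

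Inside the island, the oscillation of amplitude $R$ has period
$$
\frac{2}{\pi\eps}\int_0^1\Big(2\int_u^1vF_\gamma(Rv/Q_0)\,dv\Big)^{-1/2}du .
$$
It tends to infinity as $R\to Q_0$. Its derivative is positive, except when $\gamma=1$ and $R\leq Q_0/2$, where the period is $1/\eps$. So we get a third fan, with domain $\{0<\rho<\eps\sqrt{\gamma(b)}\}$, and a core which rotates rigidly by a rational angle. Over the interior of $\{\gamma=1\}$, the orbit of an open fundamental sector of this rotation is the zone. Its centre has as Hamiltonian a multiple of $K_0(b)$, which is constant on the hub.

In each region we choose the new coordinates smoothly in $b$, and independent of $b$ over the hub. This puts $\alpha$ in the required form up to an exact form and a term $g\,db$, where $g$ depends on $z$ only through $b$. That term is removed by moving $z$ along the Hamiltonian flow of $b$ during the time $\pm g$.
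\end{proof}

\subsection{The filling of a block}

\begin{prop}\label{fill}
A block admits a small perturbation, vanishing outside its fans, after which it has dense spots and a network. Moreover:
\begin{itemize}
\item the hub remains a product $\Sigma_0\times N$, $\Per$ is dense in $N$, and compactly supported invariant measures on $N$ have zero exponents;
\item the part of $N$ in each fan is exhausted by compact invariant sets, on which the rotation numbers stay in the range of the fan;
\item the walls miss $\Delta\times N$, for a prescribed small disc $\Delta\subset\Sigma_0$.
\end{itemize}
\end{prop}

\begin{proof}
\bu {\em First step.} Apply Lemma~\ref{open} successively to the initial fans and to those it creates, so that every rational number in the range of every fan is eventually used. An open set which meets a fan meets one of its resonances. Running through a countable basis, we can therefore make the zones dense in the initial fans, and also over the hub. Each fan of $N$ is then exhausted by compact sets bounded by separatrices.

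At a finite stage, an ergodic measure on $N$ lives on a regular invariant torus or on an elliptic or parabolic closed orbit. Its exponents vanish, and its rotation number belongs to the range of every fan, past or present, which contains its support. For a compact set $Z$, the condition that all measures supported in $Z$ have exponents less than $1/j$ is open, by subadditivity. So is the condition on their rotation numbers. We impose countably many of these conditions and get the first two items, for the fans of all generations.

\bu {\em Second step.} We show that every compact set $Z\subset N$ lies in one component of the positive set of a road. The surface $\Sigma'$ has at most two ends. Near each end, beyond $Z$, there is a periodic annulus or a fan. In the first case we put a rim in the annulus and use the form $dt$.

In the second case take two islands of the fan, with rotation numbers $\rho_1$ and $\rho_2$, the second being nearer to the end. Cut out small neighborhoods of their central orbits, with rims in the rigid cores. Let $\eta_i$ be a closed form which near the $i$--th island comes from the punctured $(\vartheta,P)$ annulus, vanishes on the side of $Z$, and is cohomologous to $d\theta-\rho_i\,dt$ on the other side. Set
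$$
\ell=dt-\frac{\eta_1-\eta_2}{\rho_2-\rho_1}.
$$
With $t$ as time, the average of $\ell$ is $1$ on the side of $Z$. Between the islands it is $(\rho_2-\rho)/(\rho_2-\rho_1)>0$, where $\rho$ is the rotation number. On the closed first island the average of $\eta_1$ is at most $1/q_1$ in modulus, $q_1$ being the denominator of $\rho_1$. So $\ell$ is positive there if we take $q_1$ large with $\rho_1$ away from $\rho_2$.

Near the second island, $\ell$ is cohomologous to a form on the punctured annulus. Orient the two essential loops by the flow. The period of this form is positive on the loop on the side of $Z$, and zero on the other loop. A loop inside the island is homologous to their sum. Hence $\ell$ is positive on compact invariant subsets of the open island. Finally, $\ell$ is exact near the outer boundary of the island, which is an invariant topological torus. We end the road there, and subtract an exact form so that $\ell$ vanishes nearby.

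After doing this at both ends, an integer multiple of $\ell$ is the differential of a phase. Taking an exhaustion by sets $Z$ and disjoint fibres in $\Sigma_0\setminus\Delta$, we get disjoint roads which link all the spots meeting the hub.

\bu {\em Third step.} Run again through a countable basis. If an open set meets none of the spots already linked, it meets a zone not yet treated. Turn this zone into a block whose hub meets the open set, and apply the first two steps. The zone is periodic where it crosses the hub of the block which created it. This periodic part is not perturbed, and it links the new spots to the old ones. Two different hubs meet only in $\Per$, so all the walls are disjoint. In the limit the linked spots are dense, so there are no others.
\end{proof}

Forgetting the parameter, we see in particular that a small perturbation gives any centre dense spots. We also call this filling.

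\subsection{The initial system}\label{initial}

\begin{prop}\label{start}
A small perturbation of $d\lambda_0$ has dense spots and a network on $Y$.
\end{prop}

\begin{proof}
We first change the Hamiltonian, and identify its level $\frac12$ with $Y$ radially. Write $\bar r=(r_1,r_3)$ and $\bar\theta=(\theta_1,\theta_3)$, and let $e_1,\dots,e_4$ be the vectors $(\pm1,0)$, $(0,\pm1)$. Fix a large integer $k$. Let $V(\theta_2)$ vanish outside four intervals with disjoint closures. In each of them let $V$ be negative, with one critical point, near which $V=-1+Q^{2k}$ in a translated coordinate $Q$. For a small $d>0$ consider
$$
\tfrac12\|\bar r\|^2+B,\qquad B=\tfrac12r_2^2+d\,V(\theta_2).
$$

\bu Set $R^2=1+2d$. Near the unit circle choose functions $c_i(\bar r)>0$ with
$$
2c_i=e_i\cdot\bar r+\sqrt{(e_i\cdot\bar r)^2+R^2-\|\bar r\|^2}
$$
when the angle between $\bar r$ and $e_i$ is at most $2\pi/5$. Choose $U_i(Q,\bar r)$ equal to $2\pi^2c_i^2Q^2$ near $Q=0$ and to $d\,Q^{2k}$ for large $|Q|$, with $Q\,\d_QU_i>0$ for $Q\neq0$. In the $i$--th well replace $d\,Q^{2k}$ by $\delta^{2k}U_i(Q/\delta,\bar r)$, where $\delta>0$ is rational, and cut this change off between $r_2^2=d$ and $r_2^2=3d/2$. The change tends to $0$ in $C^{2k-1}$ with $\delta$, and vanishes near $\{B=0\}$.

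Let $E(J,\bar r)$ be the energy above the bottom of the well, as a function of the enclosed area $J$. Its first two $\bar r$--derivatives tend uniformly to $0$ with $\delta$. This is clear for $E\geq d/4$. For $E\leq d/4$ we have $E=\delta^{2k}E_1(\delta^{-k-1}J,\bar r)$, where $E_1$ corresponds to $\frac12r_2^2+U_i$. For large $E_1$ the area is $\mathrm{const}\cdot E_1^{(k+1)/2k}+S(E_1,\bar r)$, with $\d_{E_1}^j\d_{\bar r}^lS=O(E_1^{-1/2-j})$. By implicit differentiation the first two $\bar r$--derivatives of $E_1$ are bounded, which proves the claim.

\bu Let $\Sigma=\{B<\frac12\}$, and let $b(z)$ be the component of the level of $B$ through $z$. It ranges over a tree with six edges. Near the vertex, a smooth function of $b$ will mean a smooth function of $B$. We admit as parameter surfaces $\Sigma$ and its parts over open subtrees containing the wells. They have two annular ends and the flow of $B$ has no hyperbolic point, so the previous proofs apply to them.

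In the wells we use action-angle variables depending on $\bar r$. Near the separatrix they can be taken independent of $\bar r$, with $\bar\theta$ unchanged. Away from $\bar r=0$ the system becomes
$$
\om_\Sigma+d\big(\bar r(b,\psi)\cdot d\bar\theta\big).
$$
By the claim, each curve $\psi\mapsto\bar r(b,\psi)$ has positive curvature; we parametrize it by the angle $\psi$ of its unit normal $\mathbf n(\psi)$. Cut the circle of $\psi$ at the multiples of $\pi/6$. We get twelve sets which satisfy the definition of a fan, with $\Gamma_0$ containing the wells and the vertex, except for the independence of $b$ over the hub.

That condition is replaced by the following one. Near the bottom of the $i$--th well $E=\eps c_iJ$, with $\eps=\delta^{k-1}$, so the level is $\|\bar r+\eps Je_i\|=R$ for $\psi$ within $\pi/3$ of $e_i$. If $\phi$ is the angle conjugate to $J$, then there
\begin{equation}\label{equator}
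\om=dJ\wedge d(\phi-\eps e_i\cdot\bar\theta)+d\big(R\,\mathbf n(\psi)\cdot d\bar\theta\big).
\end{equation}
On a finite cover this is the product of a disc and a centre.

\bu Apply the first step of Proposition~\ref{fill} to the twelve fans. The perturbations of Lemma~\ref{open} depend on $b$ only through $I_\rho$ and $\gamma$. So they are independent of $b$ in the four regions (\ref{equator}), which keep their product structure. The second step, lifted to the finite covers with small fibres away from $J=0$, links all the spots of each region. Every zone crosses one of these regions and is periodic there. Two adjacent regions share a fan, whose zones cross both. The third step, in which we treat one such zone for each adjacent pair, completes the proof.
\end{proof}

\section{Prescribed return maps}

\subsection{Words in shears}

On $\R^{2d}$, with coordinates $(q,p)$, let $A_f$ and $B_g$ be the time-one maps of $f(q)$ and $g(p)$. Call a map {\em balanced} when it is generated by a compactly supported Hamiltonian $K_t$ with zero Calabi invariant $\iint K_t$. Composing with a loop supported elsewhere, we may assume that each $K_t$ has zero mean.

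\begin{lemma}\label{word}
Let $\Phi$ be balanced, with $K_t$ supported in an open box $\mathsf Q=\mathsf Q_q\times\mathsf Q_p$. Fix $k$ and $\nu$. For all large $L$ one has
\begin{equation}\label{w}
\Phi=\Phi'\circ\prod_{j=1}^{m}\big(B_{g_j}B_{g_{j-1}}^{-1}\big)\big(A_{f_j}A_{f_{j-1}}^{-1}\big),\qquad m\leq\sqrt L,
\end{equation}
the factor $j=1$ acting first. Here $f_j\in C_c^\infty(\mathsf Q_q)$ and $g_j\in C_c^\infty(\mathsf Q_p)$ have $C^k$ norm at most $1$ and vanish for $j=0,m$. The map $\Phi'$ is generated by a Hamiltonian of $C^k$ norm at most $L^{-\nu}$, supported in a fixed box.
\end{lemma}

\begin{proof}
\bu Set $\square=\sum_i\d_{q_i}\d_{p_i}$. Dropping the index $i$, we have the operator identities
$$
[\square,q\d_p]=\d_p^2,\qquad[\d_p^2,p\d_q]=2\d_p\d_q,\qquad[\d_p^2,p^2\d_q]=4\d_p\d_q\,p-2\d_q ,
$$
and the symmetric ones. The function $K_t$ is the divergence of a field supported in $\mathsf Q$. Hence it is a finite sum of terms obtained from some $\square S_t$, $S_t\in C_c^\infty(\mathsf Q)$, by at most two Poisson brackets with functions of $q$ alone or of $p$ alone. We can cut these functions off in $\mathsf Q_q$ or $\mathsf Q_p$.

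\bu Fix a large $\nu'$ and let $n\to\infty$. A Fourier series multiplied by cutoffs writes $S_t$ as $\sum_l u_l(q)v_{l,t}(p)$. We distribute the coefficients so that, in a norm of fixed high order, the $u_l$ are bounded and the $v_{l,t}$ decrease rapidly. Keep $n$ terms, and note that $\square(u_lv_{l,t})=\pm\{u_l,v_{l,t}\}$. Each of the at most three brackets is a derivative along a flow of shears. Replace it by a finite difference of step $1/n$ and accuracy $O(n^{-\nu'})$. We obtain
$$
K_t=\sum_{i}w_{i,t}(p)\circ C_i+O(n^{-\nu'}),\qquad \sum_iw_{i,t}=0 .
$$
There are $O(n)$ terms, their norms add up to $O(n^3)$, and each $C_i$ is a product of at most three shears of size $O(1/n)$. The last equality holds because the weights of a difference quotient add up to zero.

\bu At frozen $t$, the flow of the $i$--th term is $C_i^{-1}B_{sw_{i,t}}C_i$. Treat $\d_t$ as one more vector field and form the symmetric splitting of the sum, with $\d_t$ in the middle. For any order $o$, a fixed composition of such symmetric steps is accurate to order $o$ \cite{Yo}. With step $n^{-4}$, the fields used in one step have total norm $O(1/n)$. By Taylor's formula the error in one step is $O(n^{-o-1})$. The exact flow has bounded derivatives, so for large $o$ the total error is $O(n^{-\nu'})$.

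We have a word of $O(n^5)$ shears. In each step the functions of $q$ add up to zero, and so do the functions of $p$. Their partial sums $f_j$, $g_j$ are therefore $O(1/n)$, and the word has the form (\ref{w}). A point at distance more than $1$ from $\mathsf Q$ is moved by only one of the two families, so it returns to its place. Thus $\Phi'$ is compactly supported and $O(n^{-\nu'})$--close to the identity. Its generating function provides the Hamiltonian. Take $n\sim L^{1/11}$ and $\nu'>11\nu$.
\end{proof}

\subsection{Realization by a small Hamiltonian}

Let $D$ be a disc centered at $0$, with $\om_D=dx_1\wedge dx_2$. Let $\Delta$ be another disc, with action-angle coordinates $(I,s)$. Multiplying both forms by a constant, we assume $\Delta=\{I<8\}$.

\begin{prop}\label{real}
Let $\Phi_1,\Phi_2$ be balanced maps of $\R^2$ and $\Phi_3$ a balanced map of $\R^4$. There is a small Hamiltonian $H$ on $\Delta\times D\times\T$, vanishing near $\d\Delta$ and independent of $x$ outside an arbitrarily small neighborhood of $0$, such that $dI\wedge ds+\om_D-dH\wedge dt$ has the following properties.
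\begin{enumerate}
\item There is a function $\cK(s,x)$, supported near $x=0$ and away from $s=0$, with $|\cK|+|\nabla_x\cK|$ arbitrarily small, such that $H=\varphi(w)$ when $w=I-\cK\notin(2,6)$. Here $\varphi'=0$ outside $(1,7)$, $\varphi''>0$ on $(1,2]$ and $\varphi''<0$ on $[6,7)$.
\item On $\{1<w<7\}$ the set $\{s=0\}$ is a global section, with coordinates $(t,E=H,x)$. The return map is symplectically conjugate to
\begin{equation}\label{ret}
W\circ\Phi_3\circ(\Phi_1\times\Phi_2),\qquad W(t,E,x)=(t+T(E),E,x).
\end{equation}
The function $T>0$ equals an integer on an interval, the {\em plateau}. The $\Phi_i$ act through conformally symplectic affine coordinates in $(t,E)$ and a homothety in $x$. These place any prescribed box in the plateau and near $x=0$.
\item The conjugacy is the identity for $w\notin(2,6)$. Away from $x=0$ it is a fixed map of $(t,E)$.
\end{enumerate}
\end{prop}

\begin{proof}
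Fix $r\geq2$; we make $H$ small in $C^r$. Let $M$ be a large integer and let the integer $L$ tend to infinity. Set
$$
v=L^{-M},\qquad\mu=v^{2r},\qquad\delta=L^{-4},\qquad a=\mu\delta,\qquad\mu\sinh\Lambda=v,
$$
so that $\Lambda=O(\log L)$. Call a function {\em moderate} when its $C^r$ norm is $O(L^C)$, with an exponent $C$ depending only on $r$. It is enough to make $H/v$ moderate; we subtract a constant from $H$ at the end. The $\Phi_i$ will act in the coordinates
$$
t=q_1,\qquad E=ap_1,\qquad x=\sqrt a\,(q_2,p_2).
$$
After a linear change in $(q_1,p_1)$, all the boxes considered lie in $|q_1|<\frac14$.

\bu {\em The background.} Put $y=I-4$. Choose odd functions $k_0,k_1$, with positive derivative on $(-3,3)$, such that
$$
k_0(y)=vy,\qquad k_1(y)=\mu\sinh\Lambda y\qquad\text{for }|y|\leq1 .
$$
We take $k_0/v$ fixed, with the behavior required of $\varphi$, and $k_1/v$ moderate, with $k_1=k_0$ for $|y|\geq2$. Divide the circle of $s$ into $L$ equal intervals, each declared {\em fast} or {\em slow}. In each interval let $\xi(s)$ be a rescaled standard bump of integral $1$. Let $c(s)$ vanish on fast intervals, and on slow intervals let it be a rescaled bump equal to $1$ on the support of $\xi$. Start with
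$$
H_0=(1-c(s))k_0(y)+c(s)k_1(y).
$$
Solve $H_0=E$ as $y=\mathcal Y_0(s,E)$. In general, if $H=E$ is solved as $y=\mathcal Y(s,t,E,x)$, then the motion of $(t,E,x)$ with time $s$ is the Hamiltonian flow of $\mathcal Y$ for $dE\wedge dt-\om_D=a\,dp\wedge dq$. We will prescribe $\mathcal Y$.

For $|E|\leq v$, a fast interval adds the integer $1/(Lv)$ to $t$, and a slow interval adds $T_0(E)=\int\d_E\mathcal Y_0\,ds$. For $|y|\leq1$ we have $\d_yH_0\geq\frac12(|H_0|+\mu)$ and $|\d_y^iH_0|\leq\Lambda^{i-1}\d_yH_0$. Differentiating the inverse function gives
\begin{equation}\label{symbol}
|\d_E^iT_0|\leq C_i\Lambda^i(|E|+\mu)^{-i-1}.
\end{equation}
Use the variable $y'=k_1^{-1}(E)$, for which $dE/dy'\asymp\Lambda(|E|+\mu)$. If the $j$--th interval is slow, $1\leq j\leq L$, approximate $T_0$ by a smoothed step function $T_j$. It is an integer on each step, and the jumps take place within $L^{-3}/10$ of the points
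$$
y'\in L^{-2}\big(\Z+\tfrac j{L+1}\big).
$$
By (\ref{symbol}) we can make $(T_j-T_0)\,dE/dy'$ moderate in $y'$ and of size $O(L^{-2}\Lambda^3)$. Let $u_j(E)$ be $\int_0^E(T_j-T_0)$, cut off between $|E|=3v/4$ and $|E|=v$. It is moderate in $y'$, with first derivative $o(1/L)$.

Add $\xi(s)u_j(E)$ to $\mathcal Y_0$. The $j$--th interval then produces a twist $W_j$ which, on $|E|\leq3v/4$, is the identity outside the set $Z_j$ of jumps. The sets $Z_j$ are at distance at least $\mathrm{const}\cdot\mu L^{-3}\gg a$ from one another and from $E=0$.

\bu {\em The moves.} In each interval we add to $\mathcal Y$ at most one further term, of one of three types:
\begin{enumerate}
\item[(i)] $\xi(s)K(x)$, in a fast interval;
\item[(ii)] $\xi(s)K(t-s/v,E,x)$, supported in $|E|\leq v/2$, in a fast interval;
\item[(iii)] $\xi(s)K(E,x)$, supported in $|E|=O(a)$, in a slow interval.
\end{enumerate}
Each composes the transition across the interval with the time-one map $\phi[K]$ of $K$. In (i) and (ii), $K$ may also depend on its own time. The terms (i) add up to $\cK$, and in their intervals $H=k_0(y-\cK)$. In the other cases, substituting $E=k_0(y')$ or $E=k_1(y')$ turns $y=\mathcal Y$ into $y=y'+(\text{added terms})$. So $H$ is well defined and $H/v$ is moderate, provided the added terms are moderate in $(s,t,y',x)$ with $y'$--derivative $o(1)$.

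Let $\varkappa$ be odd, equal to the identity near $0$, positive and unimodal on $(0,1)$, and zero on $[1,\infty)$. Let $\Psi$ be the flow of $\delta^2\varkappa(x_1/\delta)\varkappa(x_2/\delta)$ at time $\log(\delta^2/\sqrt a)=O(\log L)$. It is a move of type (i). With a cutoff $\chi$ supported in $(-\frac12,\frac12)$ and equal to $1$ near $0$, set
\begin{align*}
\mathsf A_f&=\Psi^{-1}\circ\phi\big[a\,f(t,x_1/\delta^2)\,\chi(E/v)\,\chi(x_2/\delta^2)\big]\circ\Psi,\\
\mathsf B_g&=\Psi\circ\phi\big[a\,g(E/a,x_2/\delta^2)\,\chi(x_1/\delta^2)\big]\circ\Psi^{-1}.
\end{align*}
For $\Phi_1$ we omit $x$ and $\Psi$. For $\Phi_2$ we omit $(t,E)$ and use only moves (i). If $f$ and $g$ are bounded in $C^r$, all these moves satisfy the conditions above. Indeed $av^{-r}\leq v^r$, and $E/a=\delta^{-1}\sinh\Lambda y'$ is moderate on the support of $g$. Also $|\cK|+|\nabla_x\cK|=O(\delta L\log L)$.

Apply Lemma~\ref{word} to the three maps, with $\nu$ large in terms of $M$ and $r$. The corrections $\Phi'$ are then admissible moves (i) or (ii), since the change of scale costs only a fixed power of $a^{-1}$. We perform the words (\ref{w}) of $\Phi_2$, $\Phi_1$, $\Phi_3$ in this order, with $\mathsf A$, $\mathsf B$ in place of $A$, $B$. They use $O(\sqrt L)$ intervals.

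One precaution is needed for $\Phi_3$. We write $\Phi_3=B_g^{-1}\widetilde\Phi_3B_g$, where $B_g$ is a translation in $q_2$ on a large box, and we apply the lemma to $\widetilde\Phi_3$. We choose the translation so that the $q_2$--projection of the box of $\widetilde\Phi_3$ is disjoint from that of the support of $\Phi_2$.

\bu {\em The cutoffs do not change the words.} Fix $R$ and let $\mathsf S=[-R\delta^2,R\delta^2]^2$. An orbit of the flow defining $\Psi$ needs a time at least $\mathrm{const}/\delta$ to come back to $\mathsf S$ after leaving it. Indeed, take the first quadrant and put $X=x/\delta$. Before $X_1$ can decrease, $X_2$ must increase through a fixed interval. Meanwhile $\varkappa(X_1)=O(\delta^2)$, by conservation of energy, and $X_1$ is near $1$. So $|\dot X_2|\leq C|\varkappa'(X_1)|\leq C'\sqrt{\varkappa(X_1)}=O(\delta)$.

Since $\log L\ll1/\delta$, it follows that $\Psi^{-1}(\mathsf S)\cap\Psi(\mathsf S)$ is the square $|q_2|,|p_2|\leq R$. Hence, within each word, the supports of the $\mathsf A$'s and of the $\mathsf B$'s meet only in a fixed box in the variables $(q,p)$ concerned. On any fixed box $\mathsf A_f=A_f$ and $\mathsf B_g=B_g$ for large $L$. Outside a slightly larger box a point is moved by only one family, and the product telescopes to the identity. So if we disregard the twists $W_j$, the three words give exactly $\Phi_2$, $\Phi_1$ and $\Phi_3$.

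\bu {\em The twists.} The maps $\mathsf A_f$ change $E$ by $O(a)$. Thus for $|E|\leq2v/3$ an orbit meets at most one of the sets $Z_j$ during a turn. If it does, the $\mathsf B$'s and the corrections of $\Phi_1$ and $\Phi_3$ do not act on it. The word concerned then reduces to $\mathsf A_f^{-1}W_j\mathsf A_f$, where $f$ is the current partial sum. For $|E|>v/2$, only the twists and $\Phi_2$ act.

Cut off the Hamiltonians of these maps $\mathsf A_f$ by functions of $E$, in disjoint neighborhoods of the $Z_j$. We obtain one symplectic map which conjugates all the $\mathsf A_f^{-1}W_j\mathsf A_f$ to the $W_j$. Its support misses those of $\Phi_1$ and $\Phi_3$. It also commutes with $\Phi_2$, since each $\mathsf A_f$ either does not involve $x$ or has support disjoint from that of $\Phi_2$. This gives (\ref{ret}), with $W$ the product of all the twists.
\end{proof}

\subsection{Model maps}

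Let $\bA=\left(\begin{smallmatrix}13&8\\8&5\end{smallmatrix}\right)$ act on the four-punctured sphere $O=(\T^2\setminus\frac12\Z^2)/{\pm1}$. It has sixteen fixed points on $\T^2$, including the four removed ones. We fix a point $x_*\in O$ coming from one of the others.

\begin{definition}
A compactly supported area-preserving map $G$ of a disc is a {\em model map} when there is an open set $O_G$ such that $O_G\cup\Per$ is dense, the components of $O_G$ form one finite cycle, and the first return to a component is conjugate to $\bA$ by a diffeomorphism with constant Jacobian.
\end{definition}

\begin{lemma}\label{model}
There are balanced model maps generated by small Hamiltonians.
\end{lemma}

\begin{proof}
Near a puncture, $\bA$ is the time-one map of $\mathrm{const}\cdot J\sin2\vartheta$ in symplectic polar coordinates, $J>0$. Glue in a disc $-1\leq J\leq0$, and extend this Hamiltonian with a cutoff so that it vanishes for $J\leq-\frac12$. Removing the center of one of the four discs, we get a compactly supported map of a disc. By Sard's theorem, the glued discs are densely covered by annuli of closed level curves and by open sets of fixed points. Fill the annuli, and restore the area form by Moser's argument. The result is a model map.

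To balance a model map, add in a disjoint disc a twist with the opposite Calabi invariant, fill it, and rescale it slightly to restore the exact value. This addition is small if the map is.

Now take a balanced model map as $\Phi_1$ in Proposition~\ref{real}, with no variable $x$, and fill the twist on both sides of the plateau. The suspension of a disc containing the support of $\Phi_1$ is a solid torus along which $t$ increases. It meets $\{t=0\}$ in a finite cycle of discs, with first return conjugate to $\Phi_1$. So the return map to $\{t=0\}$ is a small model map, which we balance again.
\end{proof}

\section{Construction of a dense tube}

\subsection{Tubes over roads}

\begin{definition}
Let $N$ be a $3$--manifold, $\sigma:N\to\T$ a map, and $\widehat N$ the associated $\Z$--cover. A {\em tube} is an invariant open set $\cO=(O\times\widehat N)/\Z$, with monodromy $\bA$, whose orbits lie in the leaves $\{x\}\times\widehat N$. We require $N$ to be covered by open sets, with invariant preimages, of the following two kinds.
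\begin{itemize}
\item {\em Flat:} $\om=\mathrm{const}\cdot\om_O+\om_N$, and each point has a compact invariant neighborhood on which $d\sigma$ is positive and the exponents of $\om_N$ vanish.
\item {\em Tapered:} $\sigma$ increases along the orbits, and the return map to $\{\sigma=0\}$ is $(x,t,E)\mapsto(\bA x,t+T(x,E),E)$. The leaves of the section carry the form $dt\wedge dE$. For $E$ in a compact set $\d_ET$ is bounded. Near $x_*$ the function $T$ does not depend on $x$, and $T(x_*,\cdot)$ is nowhere locally constant.
\end{itemize}
\end{definition}

We will glue tubes along flat regions where they have the same coordinate $x$ and their descriptions differ only by sliding points along the orbits. Sliding preserves $\om$. So one passes from one description to the other by convex interpolation of the two parametrizations of the orbits, using an invariant cutoff.

A tube over a road has to stop before the rims. The next lemma prepares for this.

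\begin{lemma}\label{ends}
Let $D\times N$ be a free road in $V$. A small perturbation inside $(D\times N)\cap\Per$, which keeps the spots dense there, produces a road $\Delta\times N'$ with the same phase $\sigma$ and arbitrarily small fibre, and a second map $\sigma'$, such that:
\begin{itemize}
\item $N'$ differs from $N$ only near the rims and near small holes, the components of $N'_+$ correspond to those of $N_+$, and each contains a rim;
\item each rim has a periodic collar on which $\sigma'$ is constant along the orbits, and $d\sigma'=0$ near the rest of $\d N'$;
\item the positive set of $\sigma'$ is $N'_+$ minus the closed collars;
\item $V\setminus(\Delta\times N')$ has a network.
\end{itemize}
\end{lemma}

\begin{proof}
By Lemma~\ref{remove} we may assume that the network misses the road. Cut a hole in each component of $N_+$. Then cut a companion hole next to each rim, and connect the two by an arc in the orbit space of their spot. Let $\eta$ be a closed integral form on the orbit spaces, dual to these arcs, and set $d\sigma'=d\sigma+m\eta$ with $m$ a large integer.

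Near a rim take coordinates $(t,\theta,I)$, $|I|<3$, in which the orbits are the $t$--circles, $\om_N=\mathrm{const}\cdot dI\wedge d\theta$, and $I$ increases towards the rim. The class of $d\sigma'$ is $n\,dt+(k\pm m)\,d\theta$, where $n>0$ and $k$ do not depend on $m$. Set $\rho_0=-n/(k\pm m)$. Add the compactly supported Hamiltonian which gives $\theta$ the frequency
\begin{equation}\label{vortex}
\rho_0\big(F_{\gamma(b)}(I+1)-F_{\gamma(b)}(I-1)\big),
\end{equation}
where $\gamma$ is a nonincreasing radial cutoff on $D$, equal to $1$ near $0$. It is small for large $m$. It defines a block with four fans, which we fill.

Move the rim to $I=-1$, with collar $-\frac32<I\leq-1$. At rotation number $\rho$ the average of $d\sigma'$ is $n(1-\rho/\rho_0)$. It is positive before the collar. On the collar it is zero, so after a homotopy $\sigma'$ is constant along the orbits there. The form $d\sigma$ stays positive because $\rho_0$ is small. Finally, add the networks of the blocks, with walls missing $\Delta\times N'$, and apply Lemma~\ref{remove} again.
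\end{proof}

\begin{lemma}\label{insert}
Let $\beta$ be a small compactly supported $1$--form on $\Delta\times\T$ such that the return map $G$ of $\om_\Delta+d\beta$ is a model map. Let $\chi$ be an invariant function on $N'$, equal to $0$ near the rims and to $1$ outside smaller collars. Perturb by $\chi\,(\id\times\sigma')^*\beta$. Then $O_G$ defines a tube over a finite cover of the positive set of $\sigma'$. The tube and the spots are together dense in $\Delta\times N'$. A family of disjoint roads joins each of these spots to a spot meeting $\d\Delta\times N'$.
\end{lemma}

\begin{proof}
Over a collar the perturbation comes from the orbit space, so this region stays in $\Per$. Where $\chi=1$, the system is the bundle with monodromy $G$ associated with $\sigma'$, locally a product. This gives the tube and the density.

In each cycle of components of $\Per(G)$ choose a small disc, disjoint from its iterates before its return. Let $N''$ be $N'$ with the rims moved into the part of the collars where $\chi=1$. The disc sweeps out a road over a finite cover of $N''$, with the lift of $\sigma$ as phase. Each component of its positive set reaches a collar.
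\end{proof}

\subsection{Two crossing tubes}

Far from the origin, the suspension of $G\times G$ contains a tube along each coordinate plane. We now connect these two tubes.

\begin{lemma}\label{cross}
There are a balanced model map $G$, supported in the unit disc, and a balanced map $\Phi_3$ of $\R^4$, such that the suspension of $\Phi_3\circ(G\times G)$ has the following properties. One connected tube contains the two tubes at infinity. This tube and the spots are together dense. There is a network contained in a bounded set.
\end{lemma}

\begin{proof}
In the periodic system $\R^4\times\T$, remove a disc about the origin from each coordinate plane, and connect the two rims by a band as in Lemma~\ref{merge}. With the phase $t$ this is a road, except that it is unbounded. Far from the origin its fibre coordinate is the standard coordinate of the other plane. Apply Lemmas~\ref{ends} and~\ref{insert}, with $\beta=-K\,dt$ and $K$ a small Hamiltonian generating a map $G$ of Lemma~\ref{model}. The tube is connected, since $\sigma'$ has degree one on the distant closed orbits. Everything is a product at infinity, so the roads can be cut at a large radius.

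On $\{t=0\}$ the symplectic form has changed only on a compact set, and we restore it by Moser's argument. The return map is then $\Phi_3\circ(G\times G)$, where $\Phi_3$ is compactly supported and close to the identity, hence Hamiltonian.

To balance $\Phi_3$, use the return map of a filled block (\ref{vortex}) embedded in $\R^4\times\T$. Its Calabi invariant is nonzero, with either sign according to $\rho_0$. A dilated copy, placed far from both planes, cancels the invariant of $\Phi_3$, and its spots are linked to the exterior.
\end{proof}

\subsection{The induction}

From now on $G$ and $\Phi_3$ are fixed. Take a Hamiltonian given by Proposition~\ref{real} for $(G,G,\Phi_3)$, with $|\cK|+|x||\nabla_x\cK|<\frac1{10}$, and pull the system back by a cover $t\mapsto nt$. A {\em socket} is a copy in $Y$ of its compact part $\{w\leq2,\ x\in D\}$, up to a constant factor in $\om$, whose chart extends to a periodic product chart near $\{I=0\}$. Its {\em hyperbolic part} is the suspension of $O_G$ over $1<w\leq2$.

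Call a system on $Y$ {\em admissible} when it comes with a tube $\cO$, possibly empty or disconnected, and finitely many disjoint sockets, such that:
\begin{itemize}
\item $\cO$ meets each socket in its hyperbolic part, and each component of $\cO$ meets a socket;
\item the complement $V$ of the sockets has a network, and $\cO\cup\Per$ is dense in $V$.
\end{itemize}

\begin{prop}\label{step}
Let an admissible system and a nonempty open set $U\subset V$ be given. There is a small admissible perturbation in which one component of the new tube contains $\cO$ and meets $U$. The perturbation vanishes on $\cO\cap V$. The new sockets miss $\cO$ and have arbitrarily small volume.
\end{prop}

\begin{proof}
\bu {\em The road.} Through each socket take a trivial road along $\{I=0\}$. Its base is a neighborhood of $D\times\T$, and its fibre lies in the $(I,s)$ plane. If $U$ misses $\cO$, it meets a spot, and we add a trivial road with one fibre inside $U$. Apply Lemmas~\ref{merge} and~\ref{ends} to get $\Delta\times N'$ and $\sigma'$.

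In the positive set of $\sigma'$ we mark {\em sites} $D^+\times\T\subset\Per$, each with a smaller concentric disc $D$. There is one site for each socket, with $D$ the disc of the socket. There is one more in each component which has none, chosen away from the fibre placed in $U$. We give all the annuli $D^+\setminus D$ the same area. After a homotopy, $\sigma'=nt$ on each site, for some $n\geq1$.

\bu {\em The new pieces of tube.} Take $H$ from Proposition~\ref{real} for $(G,G,\Phi_3)$ and the fibre $\Delta$. Over $D^+\setminus D$ its system is a product. Fill the two twist regions of this product, on either side of the support of $\Phi_1$, with a hub along $\d D^+$. Over the hub the factor $\Delta\times\T$ now carries a system $\om_\Delta+d\beta$ with $\beta$ small. Its return map is a model map, as in Lemma~\ref{model}. Outside the sites insert $\beta$ by Lemma~\ref{insert}, and cut the roads of that lemma along the sites. Over each site use the system just constructed, pulled back by $t\mapsto nt$.

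Each site now carries a new socket, whose volume is small with $\Delta$. Over its disc $D$ there are also the plateau, with $n$ copies of the crossing of Lemma~\ref{cross}, and two {\em arms}, on which the return map is the product of a twist and $G$. We let both arms begin inside the plateau. The inner arm ends at the new socket. The suspension of $O_G$ in an arm is connected. Through the crossings, it is connected to every piece of tube over the component of $N'_+$ containing the site.

\bu {\em Attaching an old socket.} We now extend the outer arm. In the chart of the old socket $\Delta=\{I<8c\}$, and we may assume $c<\frac1{100}$. Let $\cK^0$ and $\cK^1$ be the old and the new functions $\cK$, both written in this chart. They generate rescaled copies of $G$. We claim that they are connected by a path $\cK_w$, $6c\leq w\leq2$, such that:
\begin{itemize}
\item $\cK_w=\cK^1$ near $[6c,7c]$ and $\cK_w=\cK^0$ near $[1,2]$;
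\item $|\d_w\cK_w|<1$, and the supports stay in a compact subset of the interior of $D$;
\item $\cK_w$ generates $\sqrt a\,G(\cdot/\sqrt a)$ for some $a=a(w)>0$.
\end{itemize}
Indeed, the scaling path $\tau\cK(s,x/\sqrt\tau)$, $0<\tau\leq1$, has $C^0$ length at most $\sup(|\cK|+|x||\nabla_x\cK|)<\frac1{10}$. Scale both functions until they generate the same map. The group of compactly supported area-preserving maps of the plane is contractible, by Smale's theorem \cite{Sm} and Moser's argument. So they are then connected by a path of functions generating this map. Scaling everything further makes this middle path as short as we wish. The total length is less than $\frac12$, and the claim follows by reparametrization.

Define $w$ by $I=w+\cK_w(s,x)$. For $6c\leq w\leq2$ the Hamiltonian is a function $\varphi(w)$. It satisfies $\varphi''<0$ before $7c$, $\varphi'=0$ on $[7c,1]$, and $\varphi''>0$ after $1$. Add to it
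$$
\eps\chi(x)\psi(w),\qquad\psi\in C_c^\infty(6c,2),\qquad\psi'=c'+(w-\tfrac12)^2\ \text{ near }[7c,1].
$$
Here $c'>0$, $\eps>0$ is small, and $\chi$ is a nonincreasing radial cutoff. It vanishes near $\d D$ and equals $1$ near the supports of the $\cK_w$ and the discs $|x|^2\leq a$.

Where $\chi=1$, the energy $E$ is now an increasing function of $w$, with positive derivative. In the coordinate $\tilde x=x/\sqrt a$ the return map to $\{s=0\}$ is
$$
(\tilde x,t,E)\mapsto\big(G\tilde x,\ t+T(\tilde x,E),\ E\big),\qquad T=\frac{dw}{dE}\int_0^1(1+\d_w\cK_w)\,ds ,
$$
the integral being taken along the orbit. It preserves $d(a\lambda_D)-dE\wedge dt$, where $\lambda_D$ is the radial primitive of the area form in $\tilde x$. Hence
\begin{equation}\label{T}
d_{\tilde x}T=\frac{da}{dE}\,(G^*\lambda_D-\lambda_D).
\end{equation}
A change $t\mapsto t-\frac{da}{dE}\,g(\tilde x)$ replaces $\lambda_D$ by $\lambda_D-dg$. Near $x_*$ the map $\bA$ preserves a primitive of the area. So for the first return to a component of $O_G$ we can make $T$ independent of $\tilde x$ near $x_*$. The function $T$ is smooth on the closed disc, which bounds $\d_ET$.

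On $[7c,1]$, the sum of $T$ along a periodic orbit of $G$ is a fixed positive function divided by $\eps(c'+(w-\frac12)^2)$. It is nowhere locally constant, except for countably many values of $c'$. By (\ref{T}) this sum depends only on the component for orbits in $\Per(G)$. We choose $c'$ suitable for $x_*$ and for all these components. Then the suspension of $O_G$ is a tapered tube, which connects the outer arm to the old tube.

\bu {\em Filling the arms.} The outer arm at an old socket now runs up to $w=2$. We cover densely the complement of the tube in each arm by disjoint blocks.

The first is the region $|x|^2>a$, with a hub near $\d D$ where $\chi=0$. Its system is isomorphic to the one with $\cK=0$, since the return maps agree. For $6c<w<2$, the frequency $\varphi'+\eps\chi\psi'$ has nonzero derivative except at $w=\frac12$ and on the periodic set $\{\chi=0,\ 7c\leq w\leq1\}$. This gives two fans, with frequencies above $\eps c'\chi$. Their slices are connected and contain the hub. The rest of the region is a product, which we treat as a zone.

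Next choose round discs $D_j\subset\Per(G)$, with centers $\tilde x_j$ and radii $r_j$, whose orbits consist of disjoint discs and are dense in the part of $\Per(G)$ in the unit disc. Over $D_j$ use the coordinate $x'=\sqrt a(\tilde x-\tilde x_j)$, with a change of $t$ as above. The system becomes the part $|x'|^2<ar_j^2$ of the product of a plane and a centre. Each twist annulus gives a fan, with a small disc as hub. By the choice of $c'$, the frequency can be locally constant only where $a$ is constant, and there we proceed as for a zone. So these regions become blocks too.

Fill all these blocks. Their spots are then linked to spots of the plateau. Lemma~\ref{cross} links those to a spot which reaches the boundary of the site. The spots over $D^+\setminus D$ are also linked to this boundary, by the lifts of their networks. Lemma~\ref{insert} then links them all to $V\setminus(\Delta\times N')$, which has a network. The regions containing these different families of roads overlap only in $\Per$, so the walls are disjoint. The new system is admissible.
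\end{proof}

\begin{cor}\label{dense}
A small perturbation of $d\lambda_0$ has a connected tube which is dense in $Y$.
\end{cor}

\begin{proof}
The system of Proposition~\ref{start} is admissible, with an empty tube. Enumerate a basis of open sets of $Y$, repeating each one infinitely often. Apply Proposition~\ref{step} successively, with sockets whose volume tends to $0$. Each open set eventually meets $V$, and is then met by the tube. A point of a tube is affected by at most one later step. So in the limit the increasing union of the tubes is a dense connected tube.
\end{proof}

\section{Dense orbits and proof of Theorem~\ref{main}}

\subsection{Transitivity of a tube}

\begin{prop}\label{trans}
Let $\cO$ be a connected tube. After a small perturbation vanishing outside $\cO$, any two nonempty invariant open subsets of $\cO$ intersect.
\end{prop}

\begin{proof}
Let $\lambda>1$ be the large eigenvalue of $\bA$, and $(x^u,x^s)$ local eigencoordinates. We identify $N$ with $\{x_*\}\times N$ and write $\phi^t$ for its flow. Near $N$ the system is the product of this flow and of the linear saddle given by the monodromy. The manifold $N$ is exhausted by compact invariant sets and carries an invariant volume, so recurrent points are dense.

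The normal bundle of the flow splits invariantly into the direction of the leaves and its symplectic orthogonal, which projects isomorphically to $TO$. This gives components $(\xi^u,\xi^s,\xi^c)$. Over a compact invariant subset of $N$, crossing $k\geq0$ sheets of $\widehat N$ multiplies $\xi^u$ by $\lambda^k$, $\xi^s$ by $\lambda^{-k}$, and $|\xi^c|$ by at most $C\lambda^{k/2}$. The symmetric statement holds in negative time.

\bu {\em The windows.} Choose small closed transverse discs $\Xi_i\subset N$, with smaller open subdiscs whose orbits cover $N$. Each $\Xi_i$ lies in a compact invariant set $Z_i$, and we take the family $(Z_i)$ locally finite. In tapered parts we put the discs in $\{\sigma=0\}$. We repeat each disc four times, and lift it to a disc of $\widehat N$ which no orbit meets twice.

In a chart centered at $x_*$, fix homoclinic points $(u^\pm,0)$ and $(0,s^\pm)$ of $\bA$ on the four half-axes. Choose further points $h_i$ homoclinic to $x_*$, on distinct orbits different from those four. Set
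$$
R_i=h_i+\lambda^{-k_i}\big([u^-,u^+]\times[s^-,s^+]\big),\qquad\Pi_i=R_i\times\Xi_i .
$$
Let $\Pi_i'$ be the product of the half-size rectangle and of a fixed compact disc interior to $\Xi_i$ which contains the closed subdisc in its interior. Let $\mathcal C_c$ be the cone $|\xi^s|,|\xi^c|\leq c|\xi^u|$. For a fixed small $c$ and large $k_i$, the following properties and their time reversals hold.
\begin{enumerate}
\item[(a)] A passage from a window $\Pi_i$ to a window $\Pi_j$ sends $\mathcal C_{2c}$ into $\mathcal C_c$ and multiplies $|\xi^u|$ by at least $4$.
\item[(b)] An orbit through $\{h_i\}\times\Xi_i$ meets the windows only once.
\item[(c)] The forward orbits from the two stable sides of $R_i$ meet no further window, and converge to $N$.
\item[(d)] A curve tangent to $\mathcal C_c$ which meets $\Pi_i'$ can reach $\d\Pi_i$ only on those two sides.
\end{enumerate}
Indeed, the number of sheets crossed in (a) is bounded below, and each given value is excluded once the rectangles are small. For (b) and (c), note that $\bA^{k_i}$ sends the stable sides into the stable lines of $(u^\pm,0)$. Their forward iterates therefore stay close to the forward orbit of $h_i$, to $x_*$, and to the orbits of $(u^\pm,0)$. Property (d) holds because the rectangles are small and have a fixed shape. Each condition involves a pair with $Z_i\cap Z_j\neq\emptyset$, and holds when $k_i$ and $k_j$ are large. By local finiteness all of them can be met.

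\bu {\em The perturbation.} On each disc take two functions $f,f'$, supported in the compact disc, which are coordinates on the subdisc. Assign to its four windows the functions
$$
\eps f,\qquad-\sqrt2\,\eps f,\qquad\eps f',\qquad-\sqrt2\,\eps f',
$$
with $\eps>0$ small, depending on the disc. Extend each of them from the symplectic surface $\{h_i\}\times\Xi_i$ to a Hamiltonian supported in $\Pi_i'$ whose flow preserves this surface. Let $\kappa_i$ be its time-one map. A small perturbation in a thin flow box applies $\kappa_i$ at each crossing of $\Pi_i$. We require $\kappa_i$ to send $\mathcal C_c$ into $\mathcal C_{2c}$ and to multiply $|\xi^u|$ there by at least $\frac12$, and likewise in negative time.

Let $\mathcal V$ be a neighborhood of $N$ where the flow is the unperturbed product. For a nonempty invariant open set $U$, let $U^s$ be the set of $n\in N$ such that $U$ contains a half-orbit $((0,x^s),\phi^tn)$, $t\geq t_0$, lying in $\mathcal V$. It is open and invariant. Define $U^u$ symmetrically.

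\bu {\em The sets $U^s$ and $U^u$ are nonempty.} Suppose that $U^s=\emptyset$. Take a short arc $\Gamma\subset U$, away from the windows, with $\xi^s=\xi^c=0$. Its projection to $O$ crosses the stable line of $x_*$, which is dense. So the forward orbit of some point of $\Gamma$ must meet some $\Pi_j'$. Among all such meetings for the unperturbed flow, choose one for which the number of sheets crossed is minimal.

Continue this crossing along $\Gamma$ as long as it stays in $\Pi_j$. None of these orbits has been perturbed earlier, by minimality and (a). By (c) and (d) the continuation cannot reach $\d\Pi_j$, since $U^s=\emptyset$. So all of $\Gamma$ flows into $\Pi_j$, and after $\kappa_j$ it is tangent to $\mathcal C_{2c}$. Repeat the argument with this new arc. By (a) its $x^u$--length at least doubles at each repetition, while it stays inside a window. This is impossible. The proof for $U^u$ is symmetric.

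\bu {\em The set $U^s$ is dense.} Let $n\in U^s$ be recurrent. The set $U$ contains a short $x^u$--segment through a point of the corresponding half-orbit. Follow it in $\mathcal V$ up to the return times of $n$. We find that
\begin{equation}\label{lambda}
U\ \text{contains arcs converging in $C^1$ to the local unstable curve of $n$.}
\end{equation}
Let $z\in\Xi_i$. In a flat part, the unperturbed orbit of $(h_i,z)$ is asymptotic to the orbit of $z$ in both directions. If $z\in U^s$ is recurrent, (\ref{lambda}) and (b) give arcs in $U\cap\Pi_i$ which converge to an unstable arc through $(h_i,z)$. After $\kappa_i$, they cross the hypersurface $x^u=x^u(h_i)$ at points converging to $(h_i,\kappa_iz)$. The forward orbits of these points avoid the windows and converge to $N$. Hence $\kappa_iz\in\overline{U^s}$. By continuity, $\kappa_i$ maps $\overline{U^s}\cap\Xi_i$ into itself.

In a tapered part the two asymptotic orbits differ from that of $z$ by translations in $t$, which depend continuously on $E$. The set $\overline{U^s}$ is invariant under all translations in $t$, because $T(x_*,E)$ is irrational for a dense set of $E$. So the conclusion is the same.

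The numbers $1$ and $-\sqrt2$ generate a dense additive semigroup. Therefore $\overline{U^s}\cap\Xi_i$ is invariant under the whole flows of $f$ and $f'$, and contains either all of the subdisc or none of it. Thus $\overline{U^s}$ is open and closed in $N$, and equals $N$.

\bu Let $U'$ be another nonempty invariant open set. Choose a recurrent point $n\in U^s\cap U'^u$. The set $U'$ meets the local unstable curve of $\phi^{-t}n$ for large $t$. By (\ref{lambda}) applied to this point, it meets $U$.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}

By Corollary~\ref{dense} and Proposition~\ref{trans}, there is a $1$--form $\lambda_1$ on $Y$, arbitrarily $C^\infty$ close to $\lambda_0$, such that every nonempty invariant open set of $d\lambda_1$ is dense. By Baire's theorem, $d\lambda_1$ has a dense orbit.

The segment from $\lambda_0$ to $\lambda_1$ consists of contact forms. Gray's stability theorem gives a diffeomorphism of $Y$, close to the identity, which pulls $\lambda_1$ back to $(1+g)^{-1/2}\lambda_0$, with $g$ as small as we wish. Define $H$ by this function $g$. The level $H^{-1}(e)$ is the radial graph $\|r\|=\sqrt{2e}\,(1+g)^{-1/2}$, and the Liouville form restricts to it as $\sqrt{2e}\,(1+g)^{-1/2}\lambda_0$. Its Hamiltonian orbits therefore correspond to the orbits of $d\lambda_1$, and one of them is dense. \qed

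\end{document}
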